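\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\G}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\oo}{\mathfrak o}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title{The Brauer--Manin obstruction for random norm form equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

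\begin{abstract}
Let $K/k$ be an arbitrary extension of number fields. We prove that the Brauer--Manin obstruction is the only obstruction to the Hasse principle for $N_{K/k}(\Xi)=P(t)$, for $100\%$ of the polynomials $P$ of any prescribed factorisation type. Repeated factors, factors which are norms from extensions of $k$, and systems of equations are allowed. If $P$ has a random simple factor over $k$, the Hasse principle itself holds for $100\%$ of the equations. In some other families it fails for a positive proportion.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, $K/k$ a finite extension and $P\in k[t]$ a nonzero polynomial. Let $X$ be the variety
\begin{equation}\label{eq:one}
N_{K/k}(\Xi)=P(t)\neq 0
\end{equation}
and $X^c$ a smooth compactification. A conjecture of Colliot-Th\'el\`ene (\cite{CT}) predicts that $X$ has a rational point as soon as the Brauer--Manin set $X^c(\A_k)^{\Br}$ is nonempty. This is known in various cases where the irreducible factors of $P$ have small degree, for instance for Ch\^atelet surfaces (\cite{CTSSD}) and for products of linear polynomials over $\Q$ (\cite{BM}); see also \cite{CTHS,DSW,Shute}. For cyclic $K/k$ it follows from Schinzel's hypothesis (\cite{CTSkSD}). For general $K/k$ it is open even under that hypothesis (see \cite{HWW}).

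More is known when $P$ is chosen at random and $k=\Q$. Skorobogatov and Sofos (\cite{SS}) showed that for cyclic $K$ a positive proportion of the equations \eqref{eq:one} are soluble, also when $P$ is a product of random polynomials. For arbitrary $K$ and $100\%$ of the polynomials of given degree, Browning, Sofos and Ter\"av\"ainen (\cite{BST}) proved the integral Hasse principle when the leading coefficient is positive, and Diao (\cite{Diao}) proved the Hasse principle for rational points when $[K:\Q]$ divides the degree. These two results only see irreducible polynomials. Frei and Sofos (\cite{FS}) proved the Hasse principle for $100\%$ of the diagonal conic bundles with prescribed factorisations. In all of these $100\%$ results the Brauer--Manin obstruction is almost always absent. They leave open the case of a general field $K$ and a reducible polynomial, and the case of families in which the obstruction really occurs.

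In this article we settle both cases, over every number field. Fix finite extensions $k_1,\dots,k_r$ of $k$, integers $d_1,\dots,d_r\geq1$, nonzero finite \'etale $k$-algebras $K_1,\dots,K_s$, constants $c_j\in k^\times$ and exponents $e_{ij}\in\Z$. Let $V$ be the lattice of tuples $P=(P_1,\dots,P_r)$ with $P_i\in\OO_{k_i}[t]$ and $\deg P_i\leq d_i$. Let $X_P$ be the $k$-variety defined by
\begin{equation}\label{eq:family}
N_{K_j/k}(\Xi_j)=c_j\prod_{i=1}^r N_{k_i/k}(P_i(t))^{e_{ij}}\qquad(1\leq j\leq s)
\end{equation}
and $\prod_iN_{k_i/k}(P_i(t))\neq0$. We prove that $X_P^c(\A_k)^{\Br}\neq\emptyset$ implies $X_P(k)\neq\emptyset$ for all $P\in V$ outside a set of density zero (Theorem \ref{main}). The fields $k_i$ allow us to prescribe the factorisation over a Galois closure $L$ of $K/k$. Indeed, the minimal polynomial over $k$ of an algebraic number $a$ is the norm of its minimal polynomial over $k(a)\cap L$, and the latter stays irreducible over $L$. So every equation \eqref{eq:one} with $P$ nonconstant lies in a family \eqref{eq:family} whose general member factors over $L$ in the same way.

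In \S\ref{sec:BM} we construct unramified Brauer classes on $X_P$ from corestrictions of cyclic algebras, by a formula independent of $P$. We use them to reduce the problem, up to a set of small density, to finitely many systems $P_i(t)=b_iN_{L/k_i}(\xi_i)$. In \S\ref{sec:points} we show that such a system almost always satisfies the Hasse principle and deduce the main theorem. We then give a criterion for the obstruction to be almost always absent, and an example where it occurs for a positive proportion of $P$.

\section{The Brauer--Manin obstruction on $X_P$ when $P$ varies}\label{sec:BM}

Choose a $\Z$-basis of each $\OO_{k_i}$ and let $|P|$ be the largest absolute value of a coordinate of $P\in V$. Densities and upper densities refer to the boxes $|P|\leq H$ with $H\to\infty$. We call $P$ \emph{separable} if $\deg P_i=d_i$ for all $i$ and $\prod_iN_{k_i/k}(P_i)$ has no multiple root. The other tuples have density zero, and we consider $X_P$ only for separable $P$. Then $X_P$ is smooth and geometrically rational.

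Let $S_y$ be the set of places of $k$ which are archimedean or lie above a prime $p\leq y$. Semialgebraic sets over $\R$ and $\Q_p$ are stable under projection and have boundary of measure zero, by the theorems of Tarski--Seidenberg and Macintyre (\cite{Mac}). Hence a subset of $V$ defined by semialgebraic conditions at $S_y$, the real ones being invariant under positive scaling, has a density equal to the corresponding normalised measure.

Put $E=k_1\times\dots\times k_r$ and $A=E\times K_1\times\dots\times K_s$, and view $P$ as an element of $E[t]$. Let $Y\subset \mathrm R_{A/k}(\G_m)$ be defined by
$$N_{K_j/k}(\Xi_j)=c_j\prod_iN_{k_i/k}(x_i)^{e_{ij}}\qquad(1\leq j\leq s),$$
and let $M$ be defined by the same equations with all $c_j=1$. Then $M$ is a torus, being an extension of $\mathrm R_{E/k}(\G_m)$ by a product of norm one tori, and $Y$ is a torsor under $M$. Setting $x=P(t)$ gives a morphism $X_P\to Y$.

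\begin{lemma}\label{empty}
If $Y(k)=\emptyset$, then $X_P^c(\A_k)^{\Br}=\emptyset$.
\end{lemma}
\begin{proof}
A torsor under a torus has a rational point if the Brauer--Manin set of a smooth compactification is nonempty (\cite[\S8]{San}). So $Y^c(\A_k)^{\Br}=\emptyset$. Since $\Br(X_P^c)$ is finite modulo constants, the assertion does not depend on the choice of $X_P^c$. We choose it so that $X_P\to Y$ extends to $X_P^c\to Y^c$, and conclude by functoriality.
\end{proof}

For the rest of this section we assume $Y(k)\neq\emptyset$ and fix $(b_0,\zeta_1,\dots,\zeta_s)\in Y(k)$, where $b_0\in E^\times$. Write $E_v=E\otimes_kk_v$. Let $\Gamma\subset E^\times$ and $\Gamma_v\subset E_v^\times$ be the images of $M(k)$ and $M(k_v)$. The fibre of $X_P$ over $t\in k$ has a rational point if and only if $P(t)\in b_0\Gamma$, and similarly over $k_v$.

Fix a finite Galois extension $L/k$ which splits $A$, and $k$-embeddings $k_i\subset L$. Put
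$$\NN=\prod_iN_{L/k_i}(L^\times),\qquad \NN_v=\prod_iN_{L/k_i}\big((L\otimes_kk_v)^\times\big).$$
A norm from $L$ to $k$ is a norm from each $K_j$, so $\NN\subset\Gamma$ and $\NN_v\subset\Gamma_v$. The group $\NN_v$ is open of finite index in $E_v^\times$, and contains the units if $v$ is finite and unramified in $L$. Let $\Gamma_\A$ and $\NN_\A$ be the groups of id\`eles of $E$ with all components in $\Gamma_v$, respectively $\NN_v$. Define
$$C=\Gamma_\A/\Gamma\,\NN_\A,$$
written additively. For $x\in\Gamma_v$ let $[x]_v$ be its class in $C$.

The next lemma uses the argument of Wei (\cite[Lemma 2 and Proposition 3]{Wei}), who deduced from $H^3(k,\Z)=0$ that the algebraic Brauer classes of a norm one torus are, up to constants, corestrictions of cyclic algebras.

\begin{lemma}\label{cores}
The group $C$ is finite. For every $\psi\in\Hom(C,\Q/\Z)$ there is $\chi\in H^1(A,\Q/\Z)$ such that
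$$\psi([x]_v)=\inv_v\Cor_{A/k}(z,\chi)$$
for every place $v$ and every $z\in M(k_v)$ with image $x\in\Gamma_v$.
\end{lemma}
\begin{proof}
At unramified places every unit is the norm of a unit, so $M(\A_k)\to\Gamma_\A$ is surjective. Thus $C$ is a discrete quotient of $M(\A_k)/M(k)$, and it is killed by $[L:k]$. As $M(\A_k)/M(k)$ is the product of a compact group and a real vector space, $C$ is finite.

By global duality for tori (\cite[Corollary I.4.7 and Theorem I.4.20]{Milne}), every continuous character of finite order of $M(\A_k)/M(k)$ has the form $(z_v)\mapsto\sum_v\inv_v(z_v\cup a)$ with $a\in H^2(k,\widehat M)$. The sequence $1\to M\to\mathrm R_{A/k}(\G_m)\to\G_m^s\to1$ and Shapiro's lemma give an exact sequence
$$H^1(A,\Q/\Z)=H^2(A,\Z)\longrightarrow H^2(k,\widehat M)\longrightarrow H^3(k,\Z)^s=0.$$
Let $\chi$ be a preimage of $a$. The inverse of Shapiro's isomorphism is given by corestriction (\cite[Lemma 2]{Wei}), so $z\cup a=\Cor_{A/k}(z,\chi)$. Now apply the formula to an adelic point which is trivial outside $v$.
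\end{proof}

We fix one such $\chi=\chi_\psi$ for each $\psi$. Let $L'/k$ be a finite Galois extension containing $L$ over which all the $\chi_\psi$ vanish, and let $G=\Gal(L'/k)$. Let $S_0$ be a finite set of places containing the archimedean places, those ramified in $L'$, those where $b_0$ is not a unit, and those whose residue field has order $q_v\leq\sum_id_i[k_i:k]$.

Consider the $G$-sets $\Omega=\Hom_k(E,L')$ and $\Omega_j=\Hom_k(K_j,L')$. If $\omega\in\Omega$ factors through $k_i$, write $d_\omega=d_i$ and $e_{\omega j}=e_{ij}$. For $\nu=\sum\nu_\omega\omega\in\Z[\Omega]$ put $e_j(\nu)=\sum e_{\omega j}\nu_\omega$. For $\sigma\in G$ let $f_j(\sigma)$ be the greatest common divisor of the lengths of the orbits of $\sigma$ on $\Omega_j$, and put
$$\Lambda_\sigma=\{\nu\in\Z[\Omega]:\ \sigma\nu=\nu\text{ and } f_j(\sigma)\mid e_j(\nu)\text{ for all }j\}.$$

\begin{lemma}\label{theta}
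There are homomorphisms $\theta_\sigma:\Lambda_\sigma\to C$, for $\sigma\in G$, with $\theta_1=0$ and the following properties.
\begin{enumerate}[(a)]
\item Let $w$ be a place of $L'$ above $v\notin S_0$, with Frobenius $\sigma$. Let $x\in E_v^\times$ and $\nu(x)=\sum_\omega w(\omega(x))\,\omega$. Then $x\in\Gamma_v$ if and only if $\nu(x)\in\Lambda_\sigma$, and in this case $[x]_v=\theta_\sigma(\nu(x))$.
\item Let $n\geq1$, let $\nu\in\Z[\Omega]$ be fixed by $\sigma^n$, and put $\nu'=(1+\sigma+\dots+\sigma^{n-1})\nu$. Then $\nu\in\Lambda_{\sigma^n}$ if and only if $\nu'\in\Lambda_\sigma$, and in this case $\theta_{\sigma^n}(\nu)=\theta_\sigma(\nu')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega_A=\Omega\sqcup\Omega_1\sqcup\dots\sqcup\Omega_s$. By a $\sigma$-lift of $\nu$ we mean a $\sigma$-invariant $\lambda\in\Z[\Omega_A]$ which restricts to $\nu$ on $\Omega$ and whose coefficients on $\Omega_j$ add up to $e_j(\nu)$ for every $j$. It exists if and only if $\nu\in\Lambda_\sigma$.

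In the situation of (a), the orbits $O$ of $\sigma$ on $\Omega_A$ correspond to the factors of $A\otimes_kk_v$, which are unramified of degree $|O|$. Units are norms of units. Hence $x\in\Gamma_v$ if and only if $\nu(x)$ has a $\sigma$-lift, and every $\sigma$-lift $\lambda$ is the vector of valuations of a point of $M(k_v)$ above $x$. For $\omega\in\Omega_A$ let $\chi_\omega$ be the character of the stabiliser of $\omega$ in $G$ defined by $\chi_\psi$. By Lemma \ref{cores} and local class field theory,
\begin{equation}\label{eq:local}
\psi([x]_v)=\sum_O\lambda_\omega\,\chi_\omega(\sigma^{|O|}),
\end{equation}
where $\omega$ is any element of $O$. The left side does not depend on $\lambda$, and the right side depends only on $\psi$, $\sigma$ and $\lambda$. Every $\sigma$ is a Frobenius element by Chebotarev's theorem. So (a) defines $\theta_\sigma$ unambiguously, and $\theta_1=0$.

For (b), we have $e_j(\nu')=ne_j(\nu)$ and $f_j(\sigma^n)=f_j(\sigma)/\gcd(n,f_j(\sigma))$, which gives the equivalence. If $\lambda$ is a $\sigma^n$-lift of $\nu$, then $\lambda'=(1+\dots+\sigma^{n-1})\lambda$ is a $\sigma$-lift of $\nu'$. We claim that the right side of \eqref{eq:local} takes the same value at $(\sigma^n,\lambda)$ and $(\sigma,\lambda')$, for every $\sigma^n$-invariant $\lambda$. By linearity we may take for $\lambda$ the sum of the $\sigma^n$-orbit of some $\omega$. Let $l$ be the length of the $\sigma$-orbit of $\omega$ and $g=\gcd(l,n)$. Then $\lambda'$ is $n/g$ times the sum of that orbit, and both values equal $(n/g)\chi_\omega(\sigma^l)$.
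\end{proof}

To take account of $t=\infty$, let $\Omega^+=\Omega\sqcup\{\infty\}$, with $\infty$ fixed by $G$. In linear combinations, $\infty$ stands for the vector $-\sum_{\omega\in\Omega}d_\omega\omega$. Define binary forms
$$F_\omega(u_0,u_1)=u_0^{d_\omega}\,\omega(P)(u_1/u_0)\quad(\omega\in\Omega),\qquad F_\infty=u_0.$$
If $t=u_1/u_0$ with $u_0,u_1\in\OO_v$ coprime and $P(t)$ is invertible, then
\begin{equation}\label{eq:nu}
\nu(P(t)/b_0)=\sum_{\omega\in\Omega^+}w(F_\omega(u_0,u_1))\,\omega .
\end{equation}

Let $C_0\subset C$ be the subgroup generated by all $\theta_\sigma(a\omega+a'\omega')$, where $\sigma\in G$, the elements $\omega,\omega'\in\Omega^+$ are fixed by $\sigma$ and possibly equal, and $a\omega+a'\omega'\in\Lambda_\sigma$. We say that $P$ is \emph{regular} at $v\notin S_0$ if, modulo a place $w\mid v$, none of the forms $F_\omega$ ($\omega\in\Omega^+$) is zero and no three of them have a common zero on the projective line.

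\begin{lemma}\label{regular} Let $v\notin S_0$.
\begin{enumerate}[(a)]
\item If $P$ is regular at $v$, $t\in k_v$ and $P(t)\in b_0\Gamma_v$, then $[P(t)/b_0]_v\in C_0$.
\item If no $F_\omega$ is zero modulo $w$, then $P(t)$ is a unit for some $t\in\OO_v$.
\item The upper density of the set of $P$ which are not regular at some place outside $S_y$ tends to $0$ as $y\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The coefficients in \eqref{eq:nu} are $\sigma$-invariant and at most two are nonzero. If $\sigma$ fixes the corresponding indices, the class is in $C_0$ by definition. Otherwise the vector is $a(\omega+\sigma\omega)$ with $\sigma^2\omega=\omega$, and its class is $\theta_{\sigma^2}(a\omega)\in C_0$ by Lemma \ref{theta}(b).

(b) The reduction of $\prod_\omega F_\omega(1,t)$ is a nonzero polynomial of degree less than $q_v$.

(c) Over $\overline\Q$ the conjugates of the $P_i$ are independent polynomials. The vanishing of one form has codimension $d_\omega+1\geq2$, and the existence of a common zero of three forms has codimension at least $2$. So there is a closed subscheme $\mathcal Z$ of the affine space of $V$ over $\Z$, with generic fibre of codimension at least $2$, such that for large $p$ any $P$ which is not regular at a place above $p$ reduces into $\mathcal Z(\mathbb F_p)$. Ekedahl's sieve (\cite{Ek}) states that the upper density of the lattice points which reduce into $\mathcal Z(\mathbb F_p)$ for some $p>y$ tends to $0$.
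\end{proof}

We call $P$ \emph{admissible} if there are $t_v\in k_v$ such that $P(t_v)\in b_0\Gamma_v$ for all $v$, $P(t_v)$ is a unit for almost all $v$, and
$$\sum_v[P(t_v)/b_0]_v\in C_0.$$
Clearly $P$ is admissible if $X_P(k)\neq\emptyset$.

\begin{proposition}\label{unram}
Let $P$ be separable. For every $\psi\in\Hom(C/C_0,\Q/\Z)$ the class
$$\alpha_\psi=\Cor_{A/k}\big((P(t)/b_0,\,\Xi_1/\zeta_1,\dots,\Xi_s/\zeta_s),\ \chi_\psi\big)\in\Br(X_P)$$
belongs to $\Br(X_P^c)$. If some point of $X_P^c(\A_k)$ is orthogonal to all these classes, then $P$ is admissible.
\end{proposition}
\begin{proof}
By Lemma \ref{cores}, the invariant of $\alpha_\psi$ at a $k_v$-point above $t$ is $\psi([P(t)/b_0]_v)$. A separable $P$ is regular at almost all $v$, and at these places $\alpha_\psi$ vanishes on $X_P(k_v)$ by Lemma \ref{regular}(a). By Harari's theorem (\cite[Th\'eor\`eme 2.1.1]{Har}), an element of $\Br(X_P)$ outside $\Br(X_P^c)$ takes a nonzero value on $X_P(k_v)$ for infinitely many $v$. Hence $\alpha_\psi\in\Br(X_P^c)$.

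Take an adelic point orthogonal to the $\alpha_\psi$. By continuity we can move each component into $X_P(k_v)$ without changing the invariants. At the regular places we can then replace it by a point where $P(t_v)$ is a unit, by Lemma \ref{regular}(a) and (b). The sum $\sum_v[P(t_v)/b_0]_v$ is killed by all characters of $C/C_0$, so it lies in $C_0$.
\end{proof}

Next we show that for most $P$ all of $C_0$ is realised at small places. The point of the following lemma is that it suffices to use primes which divide the resultant of two of the forms exactly once.

\begin{lemma}\label{gens}
The group $C_0$ is generated by the elements $\theta_\sigma(\nu)$ with $\nu\in\Lambda_\sigma$ of one of the forms
\begin{equation}\label{eq:elem}
\nu=\infty,\qquad\text{or}\qquad\nu=\omega+a\omega'\ \text{ with $a\geq2$ and $\omega\neq\omega'$ in $\Omega^+$ fixed by $\sigma$.}
\end{equation}
\end{lemma}
\begin{proof}
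For a $\sigma$-invariant $\nu$, Lemma \ref{theta}(b) says that $n\nu\in\Lambda_\sigma$ if and only if $\nu\in\Lambda_{\sigma^n}$, and that then
\begin{equation}\label{eq:power}
\theta_\sigma(n\nu)=\theta_{\sigma^n}(\nu).
\end{equation}
In particular, if $\sigma^n=1$, then $n\nu\in\Lambda_\sigma$ and $\theta_\sigma(n\nu)=0$.

Consider a generator $\theta_\sigma(\nu)$ of $C_0$, with $\nu=a\omega+a'\omega'\neq0$. Multiples of $\infty$ are dealt with by \eqref{eq:power}. Otherwise we may assume $\omega\neq\omega'$, adding the term $0\cdot\infty$ if necessary. By \eqref{eq:power} we may also assume $\gcd(a,a')=1$. Write $|G|=nn'$ with $\gcd(n,n')=\gcd(a,n)=\gcd(a',n')=1$. Then $\theta_\sigma(\nu)$ is an integral combination of $\theta_\sigma(n'\nu)$ and $\theta_\sigma(n\nu)$, and by symmetry it is enough to treat the first. It equals $\theta_\tau(\nu)$, where $\tau=\sigma^{n'}$ satisfies $\tau^n=1$. Choose $a''\geq2$ with $aa''\equiv a'\pmod n$. Since $a$ is invertible modulo $n$, we get $\omega+a''\omega'\in\Lambda_\tau$ and $\theta_\tau(\nu)=a\,\theta_\tau(\omega+a''\omega')$.
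\end{proof}

\begin{lemma}\label{often}
There is a constant $c>0$ with the following property. Let $w\mid v$ have Frobenius $\sigma$, with $v\notin S_0$, and let $\nu\in\Lambda_\sigma$ be as in \eqref{eq:elem}. Then there is a congruence condition on $P$ modulo $\mathfrak p_v^2$, of density at least $c/q_v$, which guarantees that $P(t)\in b_0\Gamma_v$ and $[P(t)/b_0]_v=\theta_\sigma(\nu)$ for some $t\in k_v$.
\end{lemma}
\begin{proof}
It suffices to make \eqref{eq:nu} equal to $\nu$. Let $\pi$ be a uniformiser at $v$. The components of $P$ at the places of $E$ above $v$ are independent and uniformly distributed modulo $\pi^2$. If $\sigma$ fixes $\omega$, then $F_\omega$ has coefficients in $\OO_v$. In each case below we also require the forms not involved in $\nu$ to be units at the point considered, which only costs a constant factor.

If $\nu=\infty$, take $(u_0,u_1)=(\pi,1)$. If $\nu=\omega+a\infty$, require $v(F_\omega(0,1))=1$ and take $(\pi^a,1)$. If $\nu=\infty+a\omega'$, require the constant term of $F_{\omega'}(u_0,1)$ to have valuation $1$ and the coefficient of $u_0$ to be a unit. Then there is a simple root $u$ with $v(u)=1$, and we take $(u+\pi^a,1)$. These conditions have density $\gg1/q_v$.

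Finally let $\omega,\omega'\in\Omega$. For a given residue class modulo $\pi$, require it to be a simple zero of the reduction of $F_{\omega'}(1,t)$, and require $v(F_\omega(1,u))=1$ for the root $u\in\OO_v$ which lifts it. Then $t=u+\pi^a$ works. This condition has density $\gg q_v^{-2}$. There are $q_v$ residue classes, and each $P$ satisfies the condition for at most $d_{\omega'}$ of them.
\end{proof}

For $b=(b_1,\dots,b_r)\in E^\times$ consider the system
\begin{equation}\label{eq:aux}
P_i(t)=b_i\,N_{L/k_i}(\xi_i)\neq0\qquad(1\leq i\leq r)
\end{equation}
in the unknowns $t\in k$ and $\xi_i\in L$. Systems of this kind appear in the descent and fibration methods (\cite{CTHS}, \cite[\S9]{HW}). It is soluble over $k$ if and only if $P(t)\in b\NN$ for some $t\in k$, and over $k_v$ if and only if $P(t)\in b\NN_v$ for some $t\in k_v$.

For $y$ with $S_y\supset S_0$, let $\mathcal A_y$ be the set of $P\in V$ for which there are $t_v\in k_v$ ($v\in S_y$) with
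$$P(t_v)\in b_0\Gamma_v\qquad\text{and}\qquad\sum_{v\in S_y}[P(t_v)/b_0]_v=0\ \text{ in }C.$$
This set is defined by semialgebraic conditions at $S_y$, so it has a density.

\begin{proposition}\label{descent}\
\begin{enumerate}[(a)]
\item The upper density of the set of admissible $P\notin\mathcal A_y$ tends to $0$ as $y\to\infty$.
\item For each $y$ there is a finite set $B_y\subset b_0\Gamma$ with the following property. If $P\in\mathcal A_y$ is regular outside $S_y$, then \eqref{eq:aux} is everywhere locally soluble for some $b\in B_y$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $\varepsilon>0$. By Lemma \ref{regular}(c) there is $y_1$, with $S_{y_1}\supset S_0$, such that all $P$ outside a set of upper density less than $\varepsilon$ are regular outside $S_{y_1}$. Choose finitely many generators $\gamma=\theta_\sigma(\nu)$ of $C_0$ as in Lemma \ref{gens}. For each $\gamma$ choose $|C|$ finite sets of places outside $S_{y_1}$, consisting of places with Frobenius conjugate to $\sigma$. By Chebotarev's theorem we can take all these sets pairwise disjoint, with $\sum1/q_v$ as large as we like on each. By Lemma \ref{often} and the Chinese remainder theorem we can therefore arrange that, for $P$ outside a second set of density less than $\varepsilon$, each chosen set contains a place where $[P(t)/b_0]_v$ takes the corresponding value $\gamma$.

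Let $S_y$ contain $S_{y_1}$ and all the chosen places. Let $P$ be admissible and outside the two exceptional sets, with local points $t_v$. By Lemma \ref{regular}(a), the sum $\sum_{v\in S_{y_1}}[P(t_v)/b_0]_v$ lies in $C_0$. Write its negative as $\sum n_\gamma\gamma$ with $0\leq n_\gamma<|C|$. We change $t_v$ so as to obtain the value $\gamma$ at one place in each of $n_\gamma$ of the sets attached to $\gamma$. At the other places of $S_y\setminus S_{y_1}$ we make $P(t_v)$ a unit. This shows $P\in\mathcal A_y$.

(b) Let $P\in\mathcal A_y$. The id\`ele with components $P(t_v)/b_0$ at $S_y$ and $1$ elsewhere lies in $x\NN_\A$ for some $x\in\Gamma$. Then $b=b_0x$ satisfies
$$P(t_v)\in b\NN_v\quad(v\in S_y),\qquad b\in\NN_v\quad(v\notin S_y).$$
The elements of $b_0\Gamma$ with the second property have finitely many images in the finite group $\prod_{v\in S_y}E_v^\times/\NN_v$. Let $B_y$ contain one such element for each image. If $P$ is regular at $v\notin S_y$, it takes a unit value, which lies in $\NN_v=b\NN_v$.
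\end{proof}

\section{Rational points on $X_P$ for almost all $P$}\label{sec:points}

In \S\ref{sec:aux} we prove that for fixed $b$ the system \eqref{eq:aux} almost always satisfies the Hasse principle. In \S\ref{sec:main} this is combined with Proposition \ref{descent}.

\subsection{The system $P_i(t)=b_iN_{L/k_i}(\xi_i)$}\label{sec:aux}
We use a second moment over the coefficients of $P$, as in \cite{SS}, and weight the values of $P$ by their number of representations as a norm, as in \cite{BST} and \cite{Diao}. Since we only need one solution, an upper bound for the second moment is enough.

Fix $b\in E^\times$. Let $y$ be so large that $L/\Q$ is unramified and $b$ is a unit at all primes $p>y$, and fix a prime $\ell>y$. A subscript $\R$ or $p$ will denote the tensor product over $\Z$ with $\R$ or $\Z_p$. Put $V_S=V_\R\times\prod_{p\leq y}V_p$ and $k_S=\prod_{v\in S_y}k_v$.

A \emph{cell} $\mathcal D\subset V_S$ is the product of a bounded coordinate box with nonempty interior and a congruence class. We call it \emph{good} if there exist
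\begin{itemize}
\item an element $t_0\in k$, integral at all primes $p>y$ other than $\ell$, and a neighbourhood $\mathcal T$ of $t_0$ in $k_S$,
\item compact sets $\mathcal K_i\subset b_iN_{L/k_i}(L_\R^\times)$, and cosets $U_{i,p}$ of $\OO_{L,p}^\times$ in $L_p^\times$ for $p\leq y$,
\end{itemize}
such that
\begin{equation}\label{eq:good}
P_i(t)\in\mathcal K_i\times\prod_{p\leq y}b_iN_{L/k_i}(U_{i,p})\qquad\text{for all $i$, all $P\in\mathcal D$ and all $t\in\mathcal T$.}
\end{equation}
Norm maps are open, and the allowed $t_0$ are dense in $k_S$ by strong approximation. So every $P\in V_S$ for which \eqref{eq:aux} is soluble over $k_S$ has a neighbourhood in which all cells are good.

Fix a good cell. Let $W$ be a positive multiple of its modulus, composed of primes $p\leq y$. We take $W$ so divisible that $Wt_0$ is integral at these primes, that $t_0+W\prod_{p\leq y}\Z_p$ times an archimedean neighbourhood of $t_0$ lies in $\mathcal T$, and that $b_iN_{L/k_i}(U_{i,p})$ is stable under translation by $W\OO_{k_i,p}$.

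Let $H\to\infty$. Implied constants may depend on the data fixed so far. Let $\mathcal P=\prod_i\mathcal P_i$ be the set of $P\in V$ in the congruence class of $\mathcal D$ with $P/H$ in its box. We write $\EE$ for the mean over $\mathcal P$. Choose a multiple $h$ of $[L:k]$ with
$$\ell^h\asymp\exp\big(\log H/\sqrt{\log\log H}\big),$$
so that $\ell^h=H^{o(1)}$. Put $J=\lfloor\ell^{h/2}\rfloor$ and
$$t_j=t_0+W(\ell j+1)\ell^{-h}\qquad(1\leq j\leq J).$$
For large $H$ all $t_j$ lie in $\mathcal T$, and $\ell^ht_j$ is a unit at $\ell$.

In the next two lemmas we fix $i$ and drop it from the notation. Write $k'=k_i$, $\oo=\OO_{k'}$, $n=[k':\Q]$, $m=[L:k']$ and $N=N_{L/k'}$. Put
$$T=H\ell^{hd},\qquad a_j(P)=\ell^{hd}P(t_j).$$
Since $\ell^{hd}=N(\ell^{hd/m})$, condition \eqref{eq:good} shows that for $P\in\mathcal P_i$ the element $a=a_j(P)$ satisfies
\begin{equation}\label{eq:range}
a/T\in\mathcal K,\qquad a\in bN(U_p)\quad(p\leq y),\qquad a\in\oo_p\quad(p>y).
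\end{equation}
For $p>y$, the map $a_j$ from polynomials of degree at most $d$ over $\oo_p$ to $\oo_p$ is surjective. This is seen on the constant term if $p\neq\ell$, and on the leading term if $p=\ell$.

We normalise additive Haar measures so that rings of integers have covolume $1$ over $\R$ and measure $1$ over $\Q_p$. Put $U_p=\OO_{L,p}$ for $p>y$, and $U=\prod_pU_p$. We consider the images of these measures under $bN$.
\begin{itemize}
\item The image of the measure on $\prod_{p\leq y}U_p$ has constant density on $\prod_{p\leq y}bN(U_p)$, because $N$ is a homomorphism. Call this density $\kappa^{-1}$.
\item For $p>y$, let $\beta_p$ be the density on $\oo_p$ of the image of the measure on $U_p$.
\item The map $bN$ is a submersion on $L_\R^\times$. So there is a smooth function $\phi\geq0$ with compact support in $L_\R^\times$ such that the image of $\phi(\xi)\,d\xi$ has density $1$ near $\mathcal K$. To get it, start from a function whose image density is positive near $\mathcal K$, and divide by that density there.
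\end{itemize}
For $a\in k'$ define
$$\rho(a)=\kappa\sum_{\xi\in L\cap U,\ bN(\xi)=a}\phi(T^{-1/m}\xi).$$
For $a$ as in \eqref{eq:range} and an integer $q\geq1$, let $\beta_p(a;q)$ be the mean of $\beta_p$ on $a+q\oo_p$, and put $\beta(a;q)=\prod_{p>y}\beta_p(a;q)$. The factors with $p\nmid q$ equal $1$, and $\beta(a;q)\leq q^n$. Finally let $\delta=1/(m(n+2))$ and $Z=H^{1-\delta}$, and fix a smooth compactly supported $g\geq0$ on $k'_\R$ with integral $1$.

\begin{lemma}\label{equi}\
\begin{enumerate}[(a)]
\item We have $\rho(a)\leq\exp(O(\log H/\log\log H))$ for all $a\in k'$.
\item We have $\int_{\oo_p}\beta_p^2\leq1+C_1/p$ for $p>y$, where $C_1$ depends only on $[L:\Q]$.
\item If $a$ satisfies \eqref{eq:range} and $q=H^{o(1)}$ is a positive multiple of $W$, then
$$Z^{-n}\sum_{u\in\oo}g(u/Z)\,\rho(a+qu)=\beta(a;q)+O(H^{-\delta+o(1)}).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The $\xi$ which are counted lie in a fixed fractional ideal and have a given absolute norm, of size $O(T^n)$. The divisor bound gives the stated estimate for the number of ideals $(\xi)$. Each ideal has $O(1)$ generators with $T^{-1/m}\xi$ in the support of $\phi$.

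(b) Let $\mathfrak p\mid p$ be a prime of $k'$ of norm $Q$. The set of integral $\xi$ with $v_{\mathfrak p}(N\xi)=e$ has measure at most $(e+1)^mQ^{-e}$. The image measure is invariant under units, since $L/k'$ is unramified at $\mathfrak p$. So its density on the elements of valuation $e$ is at most $(e+1)^m(1-Q^{-1})^{-1}$. The integral of the square of the density is at most
$$(1-Q^{-1})^{-1}\sum_{e\geq0}(e+1)^{2m}Q^{-e}=1+O_m(1/p).$$
Now take the product over $\mathfrak p\mid p$.

(c) Let $U(a,q)$ be the set of $\xi\in U$ with $bN(\xi)\in a+q\oo_p$ at every $p$. By the choice of $W$, its measure is $\mu=\kappa^{-1}q^{-n}\beta(a;q)=O(1)$. It is a union of cosets of $cq\prod_p\OO_{L,p}$, for a fixed integer $c$. The left side of (c) equals
$$\kappa Z^{-n}\sum_{\xi\in L\cap U(a,q)}\Phi(T^{-1/m}\xi),\qquad\Phi(\xi)=\phi(\xi)\,g\Big(\frac{TbN(\xi)-a}{qZ}\Big).$$
The function $\Phi$ has support in a fixed compact set and Lipschitz constant at most $H^{\delta+o(1)}$. As $a/T\in\mathcal K$ and $qZ/T\to0$, the choice of $\phi$ gives $\int\Phi=(qZ/T)^n$ for large $H$. The sum over each coset of $cq\OO_L$ is a Riemann sum of mesh $H^{-1/m+o(1)}$. Adding these up, we obtain
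$$\kappa Z^{-n}\mu T^n\Big((qZ/T)^n+O(H^{\delta-1/m+o(1)})\Big)=\beta(a;q)+O(H^{(n+1)\delta-1/m+o(1)}).$$
Finally $(n+1)\delta-1/m=-\delta$.
\end{proof}

\begin{lemma}\label{moments}
Uniformly for $j\neq j'$ we have $\EE\,\rho(a_j(P))=1+O(H^{-\delta+o(1)})$ and
$$\EE\,\rho(a_j(P))\rho(a_{j'}(P))\leq\prod_{p>y,\ p\mid\ell(j-j')}(1+C_1/p)+O(H^{-\delta+o(1)}).$$
\end{lemma}
\begin{proof}
Let $j>j'$. For large $H$ the linear polynomial $R_j=W^2\ell^h(t-t_j)$ lies in $W\OO_k[t]$, and its coefficients have size $H^{o(1)}$. Put $q=W^3\ell^{hd+1}(j-j')$. For $u,u'\in\oo$, the translation
$$P\longmapsto P+uR_{j'}-u'R_j$$
preserves the congruence class of the cell and adds $(qu,qu')$ to $(a_j(P),a_{j'}(P))$. If $u,u'=O(Z)$, it moves the box by at most $H^{1-\delta+o(1)}$. By Lemma \ref{equi}(a) it then changes the mean of $\rho(a_j)\rho(a_{j'})$ by $O(H^{-\delta+o(1)})$. We average over $u,u'$ with the weights $Z^{-2n}g(u/Z)g(u'/Z)$, whose sum is $1+O(1/Z)$. Lemma \ref{equi}(c) gives
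$$\EE\,\rho(a_j)\rho(a_{j'})=\EE\,\beta(a_j;q)\beta(a_{j'};q)+O(H^{-\delta+o(1)}).$$
The function on the right is bounded by $H^{o(1)}$. It is periodic modulo the part of $q$ composed of primes $p>y$, which is prime to $W$. Up to $O(H^{-1+o(1)})$, its mean is therefore the product over these primes of
$$\int\beta_p(a_j(P);q)\,\beta_p(a_{j'}(P);q)\,dP,$$
taken over the polynomials of degree at most $d$ over $\oo_p$. Since $a_j$ and $a_{j'}$ are surjective, the Cauchy--Schwarz inequality bounds this integral by $\int\beta_p^2$. The second assertion now follows from Lemma \ref{equi}(b). The first is proved in the same way with a single factor, and then every local integral equals $\int\beta_p=1$.
\end{proof}

\begin{proposition}\label{auxHP}
Let $b\in E^\times$. The set of $P\in V$ for which \eqref{eq:aux} is soluble over every $k_v$ but not over $k$ has density zero.
\end{proposition}
\begin{proof}
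First consider a good cell. We restore the index $i$ and put
$$\Sigma(P)=\frac1J\sum_{j=1}^J\prod_{i=1}^r\rho_i\big(\ell^{hd_i}P_i(t_j)\big).$$
If $\Sigma(P)>0$, then \eqref{eq:aux} has a solution with $t=t_j$ for some $j$, because $\ell^{hd_i}$ is a norm from $L$ to $k_i$. The $P_i$ vary independently, so Lemma \ref{moments} gives $\EE\,\Sigma=1+o(1)$.

The terms $j=j'$ contribute $o(1)$ to $\EE\,\Sigma^2$, by Lemma \ref{equi}(a) and the size of $J$. Choose $C_2$, depending only on $r$ and $[L:\Q]$, with $(1+C_1/p)^r\leq1+C_2/p$. For any $D\geq1$ there are at most $J^2/D$ pairs $j\neq j'$ with $D\mid j-j'$. Expanding the product in Lemma \ref{moments}, we find
$$\EE\,\Sigma^2\leq\Big(1+\frac{C_2}{\ell}\Big)\prod_{p>y}\Big(1+\frac{C_2}{p^2}\Big)+o(1)\leq1+\frac{C_3}y+o(1),$$
where $C_3$ again depends only on $r$ and $[L:\Q]$. By Chebyshev's inequality, $\Sigma(P)=0$ for a proportion at most $C_3/y+o(1)$ of $\mathcal P$.

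Let $\mathcal U\subset V_S$ be the open semialgebraic set where \eqref{eq:aux} is soluble over $k_S$, and let $\varepsilon>0$. Choose a compact subset of $\mathcal U\cap\{|P|<1\}$ whose complement in this set has normalised measure less than $\varepsilon$. In a sufficiently fine partition of $\{|P|\leq1\}\subset V_S$ into cells, all the cells which meet the compact set are good. Hence the set in the statement has upper density at most $\varepsilon+C_3/y$. Let $\varepsilon\to0$ and $y\to\infty$.
\end{proof}

\subsection{The main theorem and applications}\label{sec:main}

\begin{theorem}\label{main}
Let $k$ be a number field and let $X_P$, for $P\in V$, be any family of the form \eqref{eq:family}.
\begin{enumerate}[(a)]
\item For all $P$ outside a set of density zero, $X_P^c(\A_k)^{\Br}\neq\emptyset$ implies $X_P(k)\neq\emptyset$. More precisely, if $Y(k)\neq\emptyset$, the admissible $P$ with $X_P(k)=\emptyset$ have density zero.
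\item The set of $P$ with $X_P(k)\neq\emptyset$ has a density. It is positive if and only if $Y(k)\neq\emptyset$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{empty} we may assume $Y(k)\neq\emptyset$. Let $\mathcal S$ be the set of $P$ with $X_P(k)\neq\emptyset$. If \eqref{eq:aux} is soluble over $k$ for some $b\in b_0\Gamma$, then $P\in\mathcal S$, because $b\NN\subset b_0\Gamma$. Apply Proposition \ref{auxHP} to the finitely many $b\in B_y$. By Proposition \ref{descent}(b), up to a set of density zero, every $P\in\mathcal A_y$ which is regular outside $S_y$ lies in $\mathcal S$. By Lemma \ref{regular}(c), the upper density of $\mathcal A_y\setminus\mathcal S$ therefore tends to $0$ as $y\to\infty$. Together with Proposition \ref{descent}(a), this shows that the admissible $P\notin\mathcal S$ have density zero. Part (a) now follows from Proposition \ref{unram}.

The elements of $\mathcal S$ are admissible, so the upper density of $\mathcal S\setminus\mathcal A_y$ also tends to $0$. Since each $\mathcal A_y$ has a density, so does $\mathcal S$.

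For positivity, consider the $P$ such that $P(0)\in b_0\NN_v$ for all $v\in S_0$, and such that no $P_i$ vanishes modulo a prime of $k_i$ outside $S_0$. The first conditions are open and nonempty, and the products $\prod_{\mathfrak p}(1-(\mathrm N\mathfrak p)^{-d_i-1})$ are positive. So these $P$ have positive density. By Lemma \ref{regular}(b), the system \eqref{eq:aux} with $b=b_0$ is everywhere locally soluble for them. By Proposition \ref{auxHP}, almost all of them lie in $\mathcal S$.
\end{proof}

One random simple factor over $k$ is enough to remove the obstruction.

\begin{corollary}\label{simple}
Let $K$ be a nonzero finite \'etale algebra over a number field $k$, let $c\in k^\times$, and suppose $k_1=k$. Then the variety
$$N_{K/k}(\Xi)=c\,P_1(t)\prod_{i=2}^rN_{k_i/k}(P_i(t))^{e_i}\neq0$$
satisfies the Hasse principle for $100\%$ of $P\in V$, and has a rational point for a positive proportion of them. In particular this holds for $N_{K/k}(\Xi)=cP_1(t)\cdots P_r(t)\neq0$ with $P_i\in\OO_k[t]$ of any given degrees.
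\end{corollary}
\begin{proof}
We can eliminate $x_1$ from the equations of $Y$ and $M$. So $Y(k)\neq\emptyset$ and $M$ satisfies weak approximation. As the groups $\NN_v$ are open, $C$ is generated by the classes $[x]_v$ with $v\notin S_0$, that is, by the subgroups $\theta_\sigma(\Lambda_\sigma)$.

Let $\omega_1\in\Omega$ correspond to $k_1$. The lattice $\Lambda_\sigma$ is generated by $f_1(\sigma)\omega_1$ and the vectors $\sum_{\omega\in O}(\omega-e_{\omega1}\omega_1)$, where $O\neq\{\omega_1\}$ runs through the orbits of $\sigma$ on $\Omega$. By Lemma \ref{theta}(b), the image of such a vector is $\theta_{\sigma^{|O|}}(\omega-e_{\omega1}\omega_1)$ for any $\omega\in O$. Hence $C=C_0$. Thus a separable $P$ is admissible as soon as $X_P$ has points everywhere locally, and Theorem \ref{main} applies.
\end{proof}

We end with a family in which the obstruction cannot be left out.

\begin{example}\label{ex}
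Let $d\geq2$ be even. For $100\%$ of the pairs $Q_1,Q_2\in\Z[t]$ of degree at most $d$, the equation
\begin{equation}\label{eq:ex}
(x_1^2+x_2^2)(x_3^2-2x_4^2)=Q_1(t)^2+2Q_2(t)^2\neq0
\end{equation}
is soluble over $\Q$ if and only if both of the following hold:
\begin{enumerate}[(i)]
\item (local condition) it is soluble over $\R$ and over every $\Q_p$;
\item (Brauer--Manin condition) for some $t\in\Q_2$, the number $Q_1(t)^2+2Q_2(t)^2$ is a nonzero sum of two squares in $\Q_2$.
\end{enumerate}
A positive proportion of the equations \eqref{eq:ex} are soluble, and a positive proportion violate the Hasse principle.
\end{example}
\begin{proof}
Take $K_1=\Q(\sqrt{-1})\times\Q(\sqrt2)$, $E=\Q(\sqrt{-2})$, $P=Q_1+Q_2\sqrt{-2}$, $b_0=1$ and $L=E(\sqrt{-1})$. By the Hasse--Minkowski theorem for the form $x_1^2+x_2^2-N_{E/\Q}(x)(x_3^2-2x_4^2)$, we have $\Gamma=E^\times\cap\Gamma_\A$. So the Artin map embeds $C$ into $\Gal(L/E)$, and $[x]_v$ is given by the Hilbert symbol $(N_{E/\Q}(x),-1)_v$.

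Let $x\in\Gamma_v$ with $v\neq2$. The symbol is clearly trivial if $v=\infty$ or $v\equiv1\pmod4$. If $v\equiv7\pmod8$, then $v$ is inert in $E$. If $v\equiv3\pmod8$, then $v$ is inert in both factors of $K_1$. In both cases $N_{E/\Q}(x)$ has even valuation, and the symbol is again trivial. Hence $C_0=0$. The norm groups of $\Q_2(\sqrt{-1})$ and $\Q_2(\sqrt2)$ generate $\Q_2^\times$, so $\Gamma_2=E_2^\times$. Therefore a separable $P$ is admissible if and only if (i) and (ii) hold. Theorem \ref{main} gives the criterion and the positive proportion of soluble equations.

Now suppose that
$$P\equiv(1+\sqrt{-2})(t^2+t+1)^{d/2}\pmod 4,$$
that $P(0)\equiv1$ modulo all odd primes up to $2d$, and that the coefficients of $P$ generate the unit ideal. These $P$ have positive density. They take a unit value at every odd prime, and there is no local condition at $2$ or $\infty$, so (i) holds. If $t=u_1/u_0$ with $u_0,u_1\in\Z_2$ coprime, then $u_1^2+u_0u_1+u_0^2$ is odd, so $u_0^{2d}N_{E/\Q}(P(t))\equiv3\pmod4$. Thus (ii) fails, and \eqref{eq:ex} has no rational solution.
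\end{proof}

\begin{remark}
\begin{enumerate}[(a)]
\item For $k=\Q$, $r=1$, $c=1$ and $K$ a field whose degree divides $d_1$, Corollary \ref{simple} is the qualitative form of Diao's theorem. The results of \cite{BST} and \cite{Diao} save an arbitrary power of $\log H$ in the size of the exceptional set, whereas we obtain no rate.
\item Theorem \ref{main} does not assume that the fibres of $X_P\to\mathbb A^1$ satisfy the Hasse principle, nor that they are split by abelian extensions. On the other hand, it makes no assertion about a given tuple $P$ or about weak approximation. For a given equation \eqref{eq:one}, Colliot-Th\'el\`ene's conjecture remains open in general.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} T.~D. Browning and L.~Matthiesen, \emph{Norm forms for arbitrary number fields as products of linear polynomials}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{50} (2017), 1383--1446.

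\bibitem{BST} T.~D. Browning, E.~Sofos and J.~Ter\"av\"ainen, \emph{Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1}, arXiv:2212.10373.

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{Points rationnels sur les fibrations}, in: Higher dimensional varieties and rational points, Springer, 2003, 171--221.

\bibitem{CTHS} J.-L. Colliot-Th\'el\`ene, D.~Harari and A.~N. Skorobogatov, \emph{Valeurs d'un polyn\^ome \`a une variable repr\'esent\'ees par une norme}, in: Number theory and algebraic geometry, London Math. Soc. Lecture Note Ser. \textbf{303}, 69--89.

\bibitem{CTSSD} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P.~Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces I, II}, J. reine angew. Math. \textbf{373} (1987), 37--107, and \textbf{374} (1987), 72--168.

\bibitem{CTSkSD} J.-L. Colliot-Th\'el\`ene, A.~N. Skorobogatov and P.~Swinnerton-Dyer, \emph{Rational points and zero-cycles on fibred varieties: Schinzel's hypothesis and Salberger's device}, J. reine angew. Math. \textbf{495} (1998), 1--28.

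\bibitem{DSW} U.~Derenthal, A.~Smeets and D.~Wei, \emph{Universal torsors and values of quadratic polynomials represented by norms}, arXiv:1202.3567.

\bibitem{Diao} Y.~Diao, \emph{Liouville function, von Mangoldt function and norm forms at random binary forms}, arXiv:2506.18065.

\bibitem{Ek} T.~Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{FS} C.~Frei and E.~Sofos, \emph{Random conic bundle surfaces satisfy the Hasse principle}, arXiv:2604.07047.

\bibitem{Har} D.~Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. \textbf{75} (1994), 221--260.

\bibitem{HWW} Y.~Harpaz, D.~Wei and O.~Wittenberg, \emph{Rational points on fibrations with few non-split fibres}, arXiv:2109.03547.

\bibitem{HW} Y.~Harpaz and O.~Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. (2) \textbf{183} (2016), 229--295.

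\bibitem{Mac} A.~Macintyre, \emph{On definable subsets of $p$-adic fields}, J. Symbolic Logic \textbf{41} (1976), 605--610.

\bibitem{Milne} J.~S. Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem{San} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. reine angew. Math. \textbf{327} (1981), 12--80.

\bibitem{Shute} A.~Shute, \emph{Polynomials represented by norm forms via the beta sieve}, arXiv:2209.08949.

\bibitem{SS} A.~N. Skorobogatov and E.~Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. \textbf{231} (2023), 673--739.

\bibitem{Wei} D.~Wei, \emph{The unramified Brauer group of norm one tori}, Adv. Math. \textbf{254} (2014), 642--663.

\end{thebibliography}

\end{document}
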